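\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bT}{\mathbb{T}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bS}{\mathbf{S}}\newcommand{\bJ}{\mathbf{J}}\newcommand{\one}{\mathbf{1}}
\newcommand{\tV}{\widetilde V}\newcommand{\tT}{\widetilde T}
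\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\Dc}{\mathbf{D}_{\mathrm{cris}}}\newcommand{\Dr}{\mathbf{D}_{\mathrm{rig}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\aug}{aug}\DeclareMathOperator{\cyc}{cyc}\DeclareMathOperator{\ram}{ram}

\title{Non-vanishing of quadratic twists for $\GSp(4)$ and $\GL(2n)$ in every odd level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal representation of $\GL(2n)$ over $\bQ$, of symplectic type, odd conductor and root number $+1$. Under genericity hypotheses at $2$ and $\infty$, we prove that infinitely many quadratic twists of $\Pi$ have nonzero central $L$-value. Nothing is assumed at odd primes or about the Galois representation modulo $2$. The theorem applies to Siegel eigenforms of genus two and level one, and to the odd symmetric powers of Ramanujan's $\Delta$.
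\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Pi$ be a cuspidal automorphic representation of $\GL(2n,\bA_\bQ)$ of symplectic type, with $n\geq2$. The basic example is the transfer of a Siegel eigenform of genus two, for which $L(s,\Pi)$ is the spinor $L$-function. We ask whether $L(\frac12,\Pi\otimes\chi)\neq0$ for some quadratic character $\chi$. This question lies behind the Bessel period that multiplies Liu's $p$-adic $L$-function for $\GSp(4)\times\GL(2)$ \cite{Liu}: for the simplest Bessel characters, the square of that period is essentially a product of two such central values \cite{FM}.

Suppose that $\Pi$ is regular algebraic, with infinitesimal character $\{\pm a_i\}$, where $a_1>\dots>a_n>0$ lie in $\frac12+\bZ$. Fix $\bar\bQ_2\cong\bC$, and let $V$ be the $2$-adic Galois representation of $\Pi$, normalized to have weight $-1$.

\begin{thm}\label{thm:main}
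Assume that $\Pi$ is unramified at $2$, and that:
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item $V$ is irreducible;
\item $\Dc(V)$ has a $\varphi$-stable Lagrangian $W$ such that $W\cap\Fil^0=0$ and $\det(\varphi|W)$ is a simple eigenvalue of $\varphi$ on $\bigwedge^n\Dc(V)$;
\item if $n\equiv1,2\pmod4$, then $a_i-a_{i+1}\geq2$ for all $i<n$.
\end{enumerate}
If $\varepsilon(\frac12,\Pi)=1$, then for every finite set $S$ of places there are infinitely many quadratic characters $\chi$, trivial at all places of $S$, such that
\[L(\tfrac12,\Pi\otimes\chi)\neq0.\]
\end{thm}

\begin{cor}\label{cor:siegel}
Let $F$ be a cuspidal Siegel eigenform of genus two, of general type, with odd level, trivial central character and weight $(l_1,l_2)$, $l_2\geq4$. Let $\Pi$ be its transfer to $\GL(4)$. Assume that the degree five Euler factor of $F$ at $2$ has no repeated root, and that $V$ is irreducible.
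\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\varepsilon(\frac12,\Pi)=1$, the conclusion of Theorem~\ref{thm:main} holds.
\item Suppose that $F$ has level one and even scalar weight. For every prime $p$ there are infinitely many imaginary quadratic fields, split at $p$, having a genus character for which the Bessel period of $F$ is nonzero. Moreover, the Koecher--Maass series of $F$ vanishes identically if and only if $L(\frac12,\Pi)=0$.
\end{enumerate}
\end{cor}

The irreducibility assumption in this corollary is automatic if one accepts the recent preprint \cite{Op}; see \S\ref{sec:end}.

\begin{cor}\label{cor:sym}
Let $f$ be a non-CM newform of weight at least $4$, odd level and trivial character. Assume that the ratio of its Satake parameters at $2$ is not a root of unity. Then $\Sym^{2n-1}f$ satisfies \textup{(H1)--(H3)} for every $n\geq2$. In particular, $\Sym^{2n-1}\Delta$ has a quadratic twist with nonzero central value if and only if $n\not\equiv2\pmod4$.
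\end{cor}

\begin{rmk}
For $n=1$ the non-vanishing of quadratic twists is due to Waldspurger \cite{Wa}; see also \cite{FH}. Its absence in higher rank is the obstacle discussed in the introduction of \cite{GI}. If $\chi$ may have arbitrary order, non-vanishing is known for $\GL(4)$ \cite{RY}, and for ordinary $\Pi$ with a non-central critical value \cite{DJR}. The congruences of \cite{KN} propagate non-vanishing among twists of fixed order, but for quadratic twists they need a first nonzero value. I know of no published theorem giving that value for general spinor $L$-functions.
\end{rmk}

\begin{rmk}
The conclusion of Theorem~\ref{thm:main} is expected for every $\Pi$ of symplectic type with root number $+1$. I have not been able to remove the hypotheses at $2$ and $\infty$. The proof quotes the classification theorems of \cite{Ta,GI,Is}. These rest on \cite{Ar} and share its dependence on the twisted weighted fundamental lemma.
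\end{rmk}

We deduce non-vanishing from the smallness of a $2$-adic Selmer group. For elliptic curves this strategy combines Smith's theorems \cite{Sm} with a $2$-converse theorem such as \cite{BT}; see \cite{KPS} for function fields. Two difficulties arise in higher rank, and both are present in level one. The parity conjecture is unavailable, so the Selmer rank of every twist could be odd. Also, the representation modulo $2$ may be trivial.

We avoid the first difficulty by using the first-order cyclotomic deformation $\tV$ of $V$. Its Selmer group has dimension at most one when $H^1_f(\bQ,V)$ is zero, and also when $H^1_f(\bQ,V)$ is a line with nonzero $2$-adic height. We prove two statements.
\begin{itemize}
\item If $\varepsilon(\frac12,\Pi)=1$ and $L(\frac12,\Pi)=0$, then $\dim\Sel(\tV)\geq2$ (Theorem~\ref{thm:conv}). The vanishing makes a theta series of half-integral weight cuspidal, and we deform that series $2$-adically. Producing Selmer classes from such deformations is the method of Ribet \cite{Ri}, Skinner--Urban \cite{SU} and Bella\"iche--Chenevier \cite{BC}; see also \cite{Wan}. The new point is that the class we obtain has height zero.
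\item Some quadratic twist satisfies $\dim\Sel(\tV\otimes\chi)\leq1$ (Theorem~\ref{thm:sel}). We add primes to the twist as in \cite{MR}, and compare twists over multiquadratic fields as in \cite{Sm}. The new point is to force all Selmer classes close to classes that come from a free module over a group ring. This removes every residual hypothesis.
\end{itemize}

\vspace{.5em}
\noindent{\bf Notation.} Put $G=\Gal(\bar\bQ/\bQ)$, and let $G_\Sigma$ be its largest quotient unramified outside $\Sigma\cup\{\infty\}$. For a prime $p$ we write $D_p$ for a decomposition group, $F_p\in D_p$ for a Frobenius lift and $\tau_p$ for a generator of tame inertia. The $2$-adic cyclotomic character is $\cyc$. The set of primes at which a character $\chi$ ramifies is $\ram\chi$, and $\chi_\ell$ is the quadratic character of odd prime conductor $\ell$. The coefficient field $K$ is a sufficiently large finite extension of $\bQ_2$, with integers $\cO$ and Robba ring $\cR$. On $\Dc(K(1))$ we have $\varphi=\frac12$, and the filtration jumps at $-1$.

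\section{Theta series and Selmer classes}

\subsection{The Selmer group}\label{sec:selmer}
A regular algebraic, essentially self-dual cuspidal representation of a general linear group is essentially tempered, and has a Galois representation compatible with the local Langlands correspondence at all primes, including $2$ \cite{BLGGT,Ca}. Thus $V$ is pure of weight $-1$ at every prime, and $H^i(\bQ_\ell,V)=0$ for odd $\ell$ and all $i$. It has an alternating pairing with values in $K(1)$ \cite{BCsign}. The jumps of $\Dc(V)$ are $-\frac12\pm a_i$.

Let $\cD_V^+\subset\Dr(V)$ be the saturated $(\varphi,\Gamma)$-submodule attached to $W$. It is isotropic. By purity, it and its quotient have no $H^0$ or $H^2$. Since $W\cap\Fil^0=0$, we have $H^1(\cD^+_V)=H^1_f(\bQ_2,V)$ \cite{Po}. Put
\[\tV=V\otimes_KK[\eta],\qquad\eta^2=0,\]
where $G$ acts on $K[\eta]$ by $1+\eta\log\cyc$. The pairing on $V$ extends to an equivariant pairing $\tV\times\tV\to K[\eta](1)$, sesquilinear for $\eta\mapsto-\eta$. The submodule
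\[\cF=H^1(\cD_V^+\otimes K[\eta])\subset H^1(\bQ_2,\tV)\]
is an isotropic direct summand of a free $K[\eta]$-module. For a quadratic $\chi$ trivial on $D_2$, let $\Sel(\tV\otimes\chi)$ be the space of global classes whose localization at $2$ lies in $\cF$.

\begin{thm}\label{thm:conv}
Assume that $\Pi$ is unramified at $2$ and satisfies \textup{(H1)--(H3)}. If $\varepsilon(\frac12,\Pi)=1$ and $L(\frac12,\Pi)=0$, then $\dim_K\Sel(\tV)\geq2$.
\end{thm}

These assumptions are in force for the rest of this section.

\subsection{A cuspidal theta series}
We first enlarge $\Pi$ so that it occurs on a definite orthogonal group. If $n\equiv2\pmod4$, insert a half-integer between $a_{n-1}$ and $a_n$. If $n\equiv1\pmod4$, do this and also insert one between $a_{n-2}$ and $a_{n-1}$. Otherwise insert nothing. We obtain $b_1>\dots>b_m$ with $m\equiv0,3\pmod4$.

For each inserted number $b$, choose a non-CM newform of weight $2b+1$, odd level and trivial character. Denote its representations by $\Pi_i$ and $V_i$, and choose a $\varphi$-eigenline $W_i\neq\Fil^0$ in $\Dc(V_i)$. Let $\Pi',V',W'$ be the sums of $\Pi,V,W$ with the $\Pi_i,V_i,W_i$. We can arrange that $L(\frac12,\Pi_i)\neq0$ and that
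\begin{equation}\label{eq:simple}
\det(\varphi|W')\text{ is a simple eigenvalue on }\textstyle\bigwedge^m\Dc(V').
\end{equation}
Indeed, \eqref{eq:simple} excludes only finitely many Satake parameters at $2$ for each successive $\Pi_i$, and infinitely many occur in prime levels \cite{Se}. A quadratic twist trivial at $2$ then gives the non-vanishing \cite{FH}. By \cite[Theorem 14.2]{Ka},
\begin{equation}\label{eq:kato}
H^1_f(\bQ,V_i)=0.
\end{equation}

Let $\mathsf U$ be the quadratic space $(-1)^m(x_1^2+\dots+x_{2m+1}^2)$. It has discriminant $1$ and is split at every prime. Fix the standard additive character, or its inverse, so that the theta series of $\mathsf U$ are holomorphic. Parameters and parabolic induction for metaplectic groups are taken with respect to this character. Put $g=m+1$.

\begin{prop}\label{prop:theta}
There is an irreducible cuspidal representation $\vartheta$ of $\Mp(2g,\bA_\bQ)$ such that:
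\begin{enumerate}[label=\textup{(\roman*)}]
\item $\vartheta_\infty$ has lowest weight $k=\lambda+(m+\frac12)$, where $\lambda$ is integral and $(k_i-i)_i=(b_1,\dots,b_m,-\frac12)$;
\item for each prime $\ell$, we have $\vartheta_\ell\subset|\cdot|^{-1/2}\rtimes\vartheta^0_\ell$, with $\vartheta_\ell^0$ tempered of parameter $\Pi'_\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply the multiplicity formula \cite{Ta} for $\SO(\mathsf U)$ to $\Pi'$, taking the generic member at each prime. The value of the archimedean character on a summand of $\Pi'$ is $(-1)^e$, where $e$ counts the $b_j$ in that summand with $j\equiv m\pmod2$ \cite{CR}. We have $e=0$ for $\Pi_i$, and $e=\lceil m/2\rceil$ is even for $\Pi$. So $\Pi'$ is the parameter of an automorphic representation $\pi$ of $\SO(\mathsf U)$.

At each place $w$, extend $\pi_w$ to $\mathrm O(\mathsf U_w)$ by letting $-1$ act as $\varepsilon(\frac12,\Pi'_w)$. The product of these signs is $1$, so the extension is automorphic. At a prime $\ell$, this extension has a nonzero tempered theta lift $\vartheta^0_\ell$ to $\Mp(2m)$, and its lift to $\Mp(2g)$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\vartheta_\ell^0$ \cite{GS,AG}. At infinity, $\pi$ has highest weight $(\lambda_1,\dots,\lambda_m)$, and the sign is
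\[(-1)^{\sum(b_i+1/2)}=(-1)^{\sum\lambda_i}.\]
This is the extension realized on pluriharmonic polynomials of degree $\sum\lambda_i$, and its lift is the module in (i) \cite{KV}.

The global lifts to $\Mp(2r)$ vanish for $r<m$, because they do so at the unramified places \cite{AG}. The lift to $\Mp(2m)$ vanishes because $L(\frac12,\Pi')=0$ \cite{Ya}. The lift to $\Mp(2g)$ is therefore cuspidal. It is nonzero by \cite[Theorem 1.3]{GQT}, since its local lifts and $L(\frac32,\Pi')$ are nonzero.
\end{proof}

Let $\theta=\sum_{x\in\bZ^g}e^{2\pi i\,{}^txZx}$. We use holomorphic cusp forms of level $\Gamma(N)\cap\Gamma_0(2^r)$ with the multiplier of $\theta^{2m+1}$. Here $N\geq3$ is odd and sufficiently divisible, and $r$ is large. Let $U$ be the Hecke operator at $2$ of $\mathrm{diag}(2\cdot1_g,2^{-1}1_g)$, normalized to act on Fourier coefficients by $a(T)\mapsto a(4T)$, up to a permutation of the cusps.

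By the theory of Jacquet modules, the nonzero eigenvalues of $U$ in weight $k$ are
\begin{equation}\label{eq:U}
2^{\sum(k_i-i)}\textstyle\prod_i\xi_i(2),
\end{equation}
where $(\xi_1,\dots,\xi_g)$ is the parameter of a spherical constituent of the normalized Siegel Jacquet module. (The normalization can be checked on the constant term of $\theta^{2m+1}$.) For $\ell\mid N$, let $U_\ell$ be the normalized operator of $\mathrm{diag}(\ell^2,1,\dots,1;\ell^{-2},1,\dots,1)$. Its nonzero eigenvalues are the $\xi(\ell^2)$ for the characters $\xi$ of $\GL(1)$ in the Klingen Jacquet module. Let $\bT$ be the $\cO$-algebra generated by these $U_\ell$ and the spherical operators away from $2N$.

By (ii), $\vartheta$ contains a holomorphic eigenform $f$ for $\bT$ and $U$ with
\begin{equation}\label{eq:f}
U_\ell f=\ell f,\qquad Uf=uf,\qquad 2^hu=\det(\varphi|W'),\qquad h=-\textstyle\sum_i(b_i+\frac12).
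\end{equation}
Here we have ordered the unitary principal series $\vartheta_2^0$ according to $W'$. Since $W'\cap\Fil^0=0$, the integer $h$ is the sum of the jumps of $W'$.

\subsection{The $2$-adic deformation}

\begin{prop}\label{prop:def}
There are integers $t_j\to\infty$, tending to $0$ in $\bZ_2$, and cuspidal eigenforms $f_j$ of weight $k+4t_j$ and the same level as $f$, with the following properties. Their eigenvalues lie in a fixed finite extension of $\bQ_2$ and converge to those of $f$ uniformly on $\bT$. Their $U$-eigenvalues $u_j$ converge to $u$.
\end{prop}
\begin{proof}
We follow Coleman's method \cite{Co}. Let $E$ be the theta series of genus $g$ of the lattice $E_8$. It has weight $4$ and is congruent to $1$ modulo $2$, so it lifts the fourth power of the Hasse invariant. Let $X(\rho)$ be the affinoid $|E|\geq|2|^\rho$ in the minimal compactification of level $\Gamma(N)$, for a small rational $\rho>0$. Let $B$ be the Banach space of cuspidal sections of weight $\lambda$ on $X(\rho)$. Since the Hodge line bundle is ample, the quotients of classical cusp forms by powers of $E$ are dense in $B$.

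The theory of canonical subgroups, which is valid at $2$ \cite[\S III.2]{Sc}, embeds $X(\rho)$ in level $\Gamma_0(2^r)$ and gives a finite Frobenius lift $X(\rho/2)\to X(\rho)$. The operator $U$ is a normalized trace for the square of this lift, so it is compact on $B$. For small $\rho$, the functions $\theta(Z)/\theta(4Z)$, $E(Z)/E(4Z)$ and $\theta^8/E$ are analytic on $X(\rho)$ and at distance less than $1$ from $1$, because this holds on the ordinary locus. In particular $f_0=f/\theta^{2m+1}$ lies in $B$.

After division by $\theta^{2m+1}E^t$, the operator $U$ in weight $k+4t$ becomes
\[U_t=U\circ\Big(\frac{\theta(Z)}{\theta(4Z)}\Big)^{2m+1}\Big(\frac{E(Z)}{E(4Z)}\Big)^t.\]
These compact operators converge in norm to $U_0$ as $t\to0$ in $\bZ_2$. Let $e_0$ be the Riesz projector of $U_0$ for the eigenvalue $u$, of rank $d$. For $t$ near $0$, it deforms to a Riesz projector $e_t$ of $U_t$ of rank $d$, with $e_t\to e_0$. The eigenvalues of $U_t$ on $e_tB$ tend to $u$.

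Let $C_t\subset B$ consist of those $b$ for which $b\,\theta^{2m+1}E^t$ is a classical cusp form. These finite-dimensional spaces increase with $t$ and have dense union. Each $C_t$ is stable under $U_t$, hence under $e_t$. So $e_tB=e_tC_t\subset C_t$ when $t$ is large and $2$-adically small. Thus $e_tB$ is a $d$-dimensional space of classical forms, defined over $K$ and stable under $\bT$.

Give these forms the supremum norm on the ordinary locus, after dividing by $\theta^{2m+1}E^t$. Isogenies of odd degree preserve this locus and the Hasse invariant. They change $\theta$ by a unit, and $E$ by a factor congruent to $1$ modulo $2$. Hence every $T\in\bT$ has norm at most $1$, and
\[\|T(fE^t)-\alpha(T)fE^t\|\leq|2t|\,\|f\|,\]
where $\alpha$ is the eigensystem of $f$. Since $e_tf_0\to f_0\neq0$, the vector $e_tf_0$ is an approximate $\alpha$-eigenvector, with error tending to $0$ uniformly on $\bT$.

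Let $\alpha_1,\dots,\alpha_d$ be the eigensystems on $e_tB$, with multiplicity. Suppose that there are $T_i$ with $|\alpha_i(T_i)-\alpha(T_i)|\geq\delta$ for every $i$. Then $\prod(T_i-\alpha_i(T_i))$ kills $e_tB$, while its $\alpha$-value has size at least $\delta^d$. For fixed $\delta$ this is impossible when $t$ is close to $0$. This gives the $f_j$. Their eigensystems have degree at most $d$ over $K$.
\end{proof}

\subsection{The limit representation}\label{sec:limit}
We may assume that $f_j$ lies in an irreducible cuspidal representation $\vartheta_j$. We pass to subsequences freely. Representations of $G_\Sigma$ of fixed dimension over $\cO$ all factor through one topologically finitely generated group, so any sequence of them has a convergent subsequence.

By \cite[Theorem 1.1]{GI}, $\vartheta_j$ has a parameter $\bigoplus\phi_i\boxtimes S_{d_i}$. Its construction by theta lifting shows that it has the infinitesimal character of $\vartheta_{j,\infty}$, which is regular. So there is an associated Galois representation $\mathsf V_j$ of dimension $2g$. By Proposition~\ref{prop:def} and Chebotarev's theorem, its character converges uniformly to that of
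\begin{equation}\label{eq:ss}
V'\oplus K\oplus K(1).
\end{equation}
This sum is multiplicity free. If some $d_i\geq2$ for infinitely many $j$, then \eqref{eq:ss} contains $M\oplus M(1)\oplus\dots\oplus M(d_i-1)$ with $\dim M=\dim\phi_i$. By weights, $M=K$ and $d_i=2$. But then $\frac12$ occurs in the infinitesimal character, which is false.

So the parameter is generic. By \cite[Theorem 1.4]{GI} and \cite{Is}, each $\vartheta_{j,\ell}$ lies in the corresponding local packet. Hence $\vartheta_{j,\ell}$ is tempered, and $\mathsf V_j$ is symplectic and pure of weight $-1$. We will also use that semisimplified local parameters are compatible with parabolic induction \cite{GS,Mo}.

Choose $e\in K[G]$ acting as $1$ on the summand $K$ of \eqref{eq:ss} and as $0$ on the others. On $\mathsf V_j$ it has a simple eigenvalue tending to $1$. Let $v_j$ be an eigenvector, and let $\mathsf V'_j$ be the irreducible summand containing it. By purity, $\det\mathsf V_j'$ is $\cyc^{\dim\mathsf V_j'/2}$ up to a character of bounded order. So the limit of $\mathsf V_j'$ contains $K(1)$ as well as $K$. It follows that $\mathsf V'_j$ is its own twisted dual, and that the pairing is nondegenerate on it.

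Take the limit of $\mathsf V_j'$ along the lattices $\cO[G]v_j$, scaling the pairings to be primitive on them. The limit is generated by a vector fixed by $e$, and carries a nonzero alternating form. Let $\mathsf E$ be its quotient by the radical of this form. Then $\mathsf E$ is symplectic, its only simple quotient is $K$, and its only simple subrepresentation is $K(1)$. Put
\[\mathsf E^\flat=K(1)^\perp,\qquad\mathsf M=\mathsf E^\flat/K(1).\]
Using any lattices on the other summands, we view $\mathsf E$ as a subquotient of a limit $\mathsf V_\infty$ of the $\mathsf V_j$.

\begin{lem}\label{lem:ell}
For odd $\ell$, the restriction of $\mathsf E$ to $D_\ell$ is $\mathsf M\oplus K\oplus K(1)$.
\end{lem}
\begin{proof}
The constituents of $\mathsf M$ have no local cohomology. So the restriction is $\mathsf M\oplus\mathsf E_0$, with $\mathsf E_0$ an extension of $K$ by $K(1)$. Suppose that $\mathsf E_0$ is not split. Then it has nonzero monodromy, so $\ell\mid N$ and $\mathsf E_0$ is pure of weight $-1$. Hence $\mathsf V_\infty$ is pure at $\ell$.

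Let $\mathsf V_j^{(i)}$ be the part of $\mathsf V_j$ on which the Frobenius eigenvalues are close to those of weight $i-1$ on $\mathsf V_\infty$. The monodromy operators converge and lower $i$ by $2$. Their $i$-th powers therefore give isomorphisms $\mathsf V_j^{(i)}\to\mathsf V_j^{(-i)}$ for large $j$. So this grading splits the monodromy filtration. Since $\mathsf V_j$ is pure, $\mathsf V_j^{(i)}$ has weight $i-1$. Thus convergent Frobenius eigenvalues eventually have the same complex absolute value as their limit.

By \eqref{eq:f}, the Klingen Jacquet module of $\vartheta_{j,\ell}$ contains a character $\xi_j$ with $\xi_j(\ell^2)\to\ell$. The numbers $\ell^{-1}\xi_j(\ell^2)$ are eigenvalues of the square of a geometric Frobenius on $\mathsf V_j$, and they tend to $1$. By Casselman's criterion for temperedness, their complex absolute values are at most $\ell^{-1}$. This is a contradiction.
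\end{proof}

\begin{lem}\label{lem:two}
There is a $(\varphi,\Gamma)$-submodule $\cD^+\subset\Dr(\mathsf V_\infty)$ whose graded pieces, for any composition series of $\mathsf V_\infty$, are as follows: $\cR$ on $K$, zero on $K(1)$, and the saturated submodules attached to $W$ and $W_i$ on $V$ and $V_i$.
\end{lem}
\begin{proof}
Put $h_j=h-4gt_j$; this is the sum of the $g$ negative jumps of $\mathsf V_j$. By \eqref{eq:U}, $\mathsf V_j$ is semistable at $2$, and $g$ of its $\varphi$-eigenvalues $\beta$ have product $2^{h_j}u_j$. The others are the $1/(2\beta)$. By weak admissibility each $\beta$ has slope at least $-4t_j-O(1)$, and so each has slope $-4t_j+O(1)$. The others have slope $4t_j+O(1)$. The $\beta$ therefore cut out a monodromy-stable subspace, and hence a submodule $\cD_j^+\subset\Dr(\mathsf V_j)$ of rank $g$.

Let $\cR(\delta_j)$ be the crystalline module of rank one with eigenvalue $2^{h_j}u_j$ and jump $h_j$. The jump of $\det\cD_j^+$ is at least $h_j$, so
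\[\cR(\delta_j)\subset\det\cD_j^+\subset\textstyle\bigwedge^g\Dr(\mathsf V_j).\]
The $\delta_j$ converge to the character $\delta$ with eigenvalue $2^hu$ and jump $h$.

The eigenvalue $2^hu$ occurs exactly once on the $g$-th exterior power of $\Dc$ of \eqref{eq:ss}. Indeed, complex absolute values force the factor from $K$ to occur and that from $K(1)$ not to occur, and then \eqref{eq:simple} applies. Hence $\mathrm{Hom}(\cR(\delta),\bigwedge^g\Dr(\mathsf V_\infty))$ has dimension at most one.

We now continue this period analytically, as in \cite{Ki}. Regard the pairs $(\mathsf V_j|_{D_2},\delta_j)$ as points of the product of a framed deformation space and the character space. Take their reduced Zariski closure in a small affinoid around the limit. The cohomology of $\bigwedge^g\Dr\otimes\delta^{-1}$ in this family is computed by a perfect complex compatible with base change \cite{KPX}. By semicontinuity its fibrewise $H^0$ has constant dimension one near the limit. So $H^0$ is a line bundle there, compatible with base change. A generator satisfies the Pl\"ucker relations at a Zariski dense set of points, hence at the limit. We obtain a saturated $\cD^+$ of rank $g$ with $\cR(\delta)\subset\det\cD^+$.

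By the uniqueness of the eigenvalue, the graded pieces of $\cD^+$ have the asserted saturations. The jumps of these saturations add up to $h$. A proper inclusion strictly lowers the total jump, so $\cR(\delta)\subset\det\cD^+$ forces every graded piece to be saturated.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}
If $\mathsf M=0$, the two lemmas show that the extension $\mathsf E$ of $K$ by $K(1)$ splits at every prime. By Kummer theory it splits, a contradiction. So $\mathsf M\neq0$.

Each simple quotient of $\mathsf M$ gives a non-split extension of $K$, whose class lies in $H^1_f$ by Lemma~\ref{lem:two}. By \eqref{eq:kato}, that quotient is $V$. Since $\mathsf M$ is self-dual and multiplicity free, $\mathsf M=V$. We obtain a nonzero $x\in H^1_f(\bQ,V)$. As $\eta H^1_f(\bQ,V)\subset\Sel(\tV)$, we may assume that $x$ spans $H^1_f(\bQ,V)$.

Write $\mathbf H^i$ for the cohomology of the Selmer complexes \cite{Po} of $K(1)$, $\mathsf E^\flat$ and $V$, with the condition induced by $\cD^+$ at $2$ and the strict condition at primes dividing $N$. These complexes form an exact triangle. Let $\partial$ be its connecting map. The complex of $K(1)$ computes cohomology with compact support, so $\mathbf H^3(K(1))=K$. The group $\mathbf H^3(\mathsf E^\flat)$ is a quotient of the dual of $H^0(\bQ,\mathsf E/K(1))=0$. The complex of $V$ lies in degrees $1,2$ and has Euler characteristic zero, so $\dim\mathbf H^2(V)=1$. Therefore
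\[\partial:\mathbf H^2(V)\longrightarrow\mathbf H^3(K(1))\]
is an isomorphism.

By the two lemmas, the class of $\mathsf E$ lifts $x$ to $\mathbf H^1(\mathsf E^\flat)$. Thus $\partial x=0$. Let $\beta$ be the Bockstein map of the deformation over $K[\eta]$. It anticommutes with $\partial$, so $\partial\beta x=0$, and hence $\beta x=0$. So $x$ lifts to $\Sel(\tV)$. This lift and $\eta x$ are linearly independent.\qed

\section{Selmer groups of quadratic twists}

\begin{thm}\label{thm:sel}
Let $V$ and $\cF$ be as in \S\ref{sec:selmer}, with $V$ irreducible. For every finite set $S$ of primes, there is a nontrivial even quadratic character $\chi$, trivial on $S\cup\{2\}$, with $\dim_K\Sel(\tV\otimes\chi)\leq1$.
\end{thm}

Only the notation of \S\ref{sec:selmer} is retained in this section. The first three subsections concern group rings and do not involve $V$.

\subsection{Flat cocycles}\label{sec:flat}
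Let $N\geq4$, and let $L/\bQ$ be a finite Galois extension containing $\mu_{2^{N+1}}$, with group $\Gamma$. For $j\leq N$, put $R_j=(\bZ/2^j)[\Gamma]$, with the involution $\gamma^*=\cyc(\gamma)\gamma^{-1}$. An element $a+a^*$ is called a \emph{trace}. A Hermitian matrix is \emph{even} if each diagonal entry is a scalar plus a trace. Let $\aug:R_1\to\bF_2$ be the augmentation.

Let $\chi$ be a quadratic character nontrivial on $G_L$, cutting out $L_\chi/L$. Shapiro's lemma identifies $H^1(\bQ,R_j\otimes\chi)$ with $H^1(L,\bZ/2^j\otimes\chi)$. If $y$ is a cocycle in $R_j\otimes\chi$ and $u$ lies in an $R_j$-module $M$, then $yu$ is a cocycle in $M\otimes\chi$. The map $(a,u)\mapsto a^*u$ gives local cup products with values in $M$. If $p$ splits in $L_\chi$, then for a suitable $\tau_p$,
\begin{equation}\label{eq:cup}
\pr{y,x}_p=y(\tau_p)^*x(F_p)-y(F_p)^*x(\tau_p).
\end{equation}
By \emph{reciprocity} we mean the relation $\sum_p\pr{y,x}_p=0$ for global cocycles. The real place contributes nothing, because $L$ is totally complex.

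Fix a prime $v$ that splits in $L$ and is inert for $\chi$. Choose $\sigma=F_v$ in $\ker\chi_v$. Thus $\sigma$ acts on every $M\otimes\chi$ as $-1$.

Let $\Sigma$ be a finite set containing $2$ and the primes ramified in $L$. Suppose that the primes of $\ram\chi\setminus\Sigma$ split in $L$. A cocycle in $M\otimes\chi$ is \emph{flat outside $\Sigma$} if it is unramified outside $\Sigma\cup\ram\chi$, and vanishes on $D_\ell\cap\ker\chi$ for each $\ell\in\ram\chi\setminus\Sigma$.

For $M$ free over $\bZ/2^j$, this local condition is self-dual. Indeed, it has order $|M/2|$ in a group of order $|M/2|^2$, and it is isotropic because the $2^j$-th roots of unity are squares in $\bQ_\ell$. Flat local classes lift from $R_j$ to $R_N$.

A set $Q\subset\Sigma$ of primes split in $L_\chi$ is \emph{detecting} if every flat class in $H^1(L,\bF_2)$ that is trivial above $Q$ is $0$ or $\chi$.

\begin{lem}\label{lem:basic}
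\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $Q$ be detecting. If a flat cocycle $x$ in $M\otimes\chi$ vanishes at $\sigma$ and on $D_q$ for all $q\in Q$, then $x|_{G_L}=0$ and $2x=0$.
\item Let $\Sigma_1\subset\Sigma$, and suppose that every flat class in $R_{j'-j}\otimes\chi$ trivial on $\Sigma_1$ is zero. Let $y$ be a flat cocycle in $R_j\otimes\chi$, with given local lifts to $R_{j'}\otimes\chi$ on $\Sigma$. Then $y$ has a flat lift with the given localizations on $\Sigma\setminus\Sigma_1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) If the group generated by $x(G_L)$ is nonzero, project it onto $\bF_2$. This gives a nonzero flat class that is trivial above $Q$ and at $\sigma$, which is impossible. So $x$ factors through $\Gal(L_\chi/\bQ)$, in which $\sigma$ is central. The identity $x(\sigma g)=x(g\sigma)$ gives $2x=0$.

(ii) This is Poitou--Tate duality. The hypothesis kills both the obstruction to lifting and the obstruction to correcting the localizations of a lift.
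\end{proof}

By (i), a flat class in $H^1(L,\bZ/2^j\otimes\chi)$ trivial above $Q$ is a multiple of the class of $(1-\chi)/2$. So the hypothesis of (ii) holds if $\Sigma_1$ contains $Q$ and one prime that splits in $L$ and is inert for $\chi$. If $y$ vanishes on $D_v$ and its lift is locally trivial at $v$, we can make the lift vanish on $D_v$ by adding a coboundary divisible by $2^{j-1}$.

\subsection{Blocks of primes}\label{sec:blocks}
In this subsection and the next, $\Sigma$ contains $v$ and $\ram\chi$. Let $\Omega$ be a finite quotient of $G_\Sigma$ through which all $R_1$-valued cocycles factor. Let $\sigma'$ be a product of squares in $G_L$. A prime $\ell\notin\Sigma$, with a choice of $F_\ell\in\ker\chi_\ell$, is \emph{ordinary} if $F_\ell=\sigma$ in $\Omega$. It is \emph{special} if $F_\ell=\sigma\sigma'$ in $\Omega$.

In both cases $\nu(F_\ell)=\nu(\sigma)$ for every cocycle $\nu$ of $G_\Sigma$ with values in an $R_1$-module. Duality then gives $\kappa_\ell\in Z^1(G_{\Sigma\cup\{\ell\}},R_1)$, locally trivial on $\Sigma\setminus\{v\}$, with
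\[\kappa_\ell(\sigma)=0,\qquad\kappa_\ell(\tau_v)=\kappa_\ell(\tau_\ell)=1.\]
Its augmentation is the character $\chi_v\chi_\ell$, written additively.

A \emph{block} is an even number of such primes $\ell_1,\ell_2,\dots$. Its character $\psi=\prod\chi_{\ell_i}$ is even and trivial on $\Sigma$. Put $\kappa_i=\kappa_{\ell_i}$ and $k_{ij}=\kappa_j(F_{\ell_i})$. Reciprocity gives $k_{ij}=k_{ji}^*$.

Each $k_{ii}$ is a trace. This is a form of the computation of spins at involutions in \cite{FIMR}. To see it, let $\gamma\in\Gamma$ be an involution, view $\kappa_i$ in $H^1(L,\bF_2)$, and take its Evens norm in $H^2(L^\gamma,\bF_2)$. The local invariants vanish away from $\ell_i$. Above $\ell_i$, they add up to the coefficient of $\gamma$ in $k_{ii}$. So this coefficient is zero. The coefficient of $1$ then vanishes because $\aug k_{ii}=0$.

Let $\bS$ be the matrix obtained from $(k_{ij})$ by adding scalars on the diagonal so that each row sum has augmentation $1$. The scalar added in row $i$ is the exponent $e_i$ for which $\chi\psi(F_{\ell_i}\tau_{\ell_i}^{e_i})=1$. A cocycle with values in an $R_1$-module, unramified outside $\Sigma\cup\ram\psi$, is uniquely $\nu+\sum\kappa_iu_i$ with $\nu$ unramified outside $\Sigma$. It is flat for $\chi\psi$ exactly when
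\begin{equation}\label{eq:flat}
\bS u=\one\,\nu(\sigma).
\end{equation}
Here $\one$ is the column of ones. We write $\bJ$ for a square matrix of ones.

\begin{lem}\label{lem:realize}
There is a trace $s_0\in R_1$ with the following property. Every Hermitian matrix of even size, with row sums of augmentation $1$ and diagonal entries in $s_0+\bF_2$, is the matrix $\bS$ of a block of ordinary primes. There is also a trace $s_1$ such that the same holds with $\ell_1$ special, if the first diagonal entry lies in $s_1+\bF_2$ instead.
\end{lem}
\begin{proof}
Given finitely many primes $\ell_j$, Chebotarev's theorem supplies infinitely many ordinary $\ell$ with any prescribed values $\kappa_j(F_\ell)$. Indeed, we may multiply $\sigma$ by conjugates of the $\tau_{\ell_j}$.

We claim that, for some $s_0$ and some finite exceptional set, every prescription avoiding that set is realized by infinitely many $\ell$ with $\kappa_\ell(F_\ell)=s_0$. Otherwise, choose a failing prescription for each of the finitely many candidates $s_0$, on pairwise disjoint sets of primes. Their union would be realized by only finitely many primes.

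Now choose the primes one at a time outside the exceptional set, starting with the special one if there is one.
\end{proof}

The Hermitian matrix
\begin{equation}\label{eq:triangle}
\begin{bmatrix}a+a^*&a&a^*\\a^*&0&a^*\\a&a&0\end{bmatrix}
\end{equation}
has row sums zero. Sums of such matrices show that, in size at least three, any traces can be the diagonal of a Hermitian matrix with row sums zero.

\begin{lem}\label{lem:blocks}
There exist blocks of the following three kinds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Six primes, the first one special, with $\bS$ invertible and $\bS\one=\one$.
\item For given $\gamma\in\Gamma$, six ordinary primes such that $\bS u=0$ has a solution with $\sum u_i=1+\gamma$.
\item For given $r$ divisible by $4$, a union of $r/2$ triples of ordinary primes, such that $\bS u=\one b$ holds exactly when the sum of the $u_i$ over each triple is $b$.
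\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\Delta$ be the matrix \eqref{eq:triangle} with $a+a^*=s_0+s_1$. Take
\[\bS=s_0\bJ+\bS',\qquad\bS'=\begin{bmatrix}1+\Delta&1+\bJ\\1+\bJ&\bJ\end{bmatrix}.\]
Then $\bS\one=\one$. Decomposing $R_1^3$ into constant vectors and vectors of sum zero shows that $\bS'$ is invertible. If $\bS u=0$, then $\sum u_i=\one^*\bS u=0$. So $\bS'u=0$ and $u=0$.

(ii) Take a Hermitian $4\times4$ matrix with row sums zero and diagonal $(s_0,s_0,s_0,\gamma^{-1}s_0\gamma)$. Conjugate it by $\mathrm{diag}(1,1,1,\gamma)$. Extend it to a Hermitian $6\times6$ matrix with last two columns ${}^t(1,1,1,\gamma,s_0+1,0)$ and ${}^t(0,0,0,0,0,s_0+1)$. This kills ${}^t(1,1,1,\gamma,0,0)$.

(iii) Take $\bS=s_0\bJ+\mathrm{diag}(\bJ,\dots,\bJ)$. The equation forces the sums over all triples to agree. The number of triples is even, so $\sum u_i=0$, and the assertion follows.
\end{proof}

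\subsection{Moves}
Let $P\subset\Sigma$ be a set of primes split in $L_\chi$, and let $A$ be an even Hermitian matrix over $R_1$ indexed by $P$. For a cocycle $y$ with reduction $\bar y$ modulo $2$, let $Ay$ be the family of local classes supported on $P$ given by
\[(Ay)(F_p)=0,\qquad(Ay)(\tau_p)=\textstyle\sum_qA_{pq}\,\bar y(F_q).\]

A \emph{move of level $s$ and symbol $A$} is an even quadratic character $\psi$, trivial on $\Sigma$ and ramified only at primes split in $L$, with the following properties.
\begin{enumerate}[label=(M\arabic*)]
\item There is an $R_1$-valued cocycle $\kappa$, locally trivial on $\Sigma$, such that for every $R_1$-module the map $\nu\mapsto\nu+\kappa\nu(\sigma)$ is a bijection from the cocycles of $G_\Sigma$ to the cocycles flat for $\chi\psi$.
\item Let $y\in Z^1(G_\Sigma,R_{s+1}\otimes\chi)$ vanish on $D_v$. Then there is a flat cocycle $y'$ in $R_{s+1}\otimes\chi\psi$ with $y'\equiv y\pmod2$ and $y'(\sigma)=0$, whose local classes on $\Sigma\setminus\{v\}$ are those of $y+2^sAy$. The same holds for every Galois subfield of $L$ containing $\mu_{2^{N+1}}$.
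\end{enumerate}
In (M2) we allow some of the $D_p$, $p\in\Sigma\setminus\{v\}$, to be conjugated once and for all by an inertia element at a prime of $\ram\psi$. This changes the sign of the local classes for $\chi\psi$ at $p$. It does not affect any object unramified on $\ram\psi$.

The cocycle $y'$ may ramify at $v$. We have $y'(\tau_v)=2^sm$ for some $m\in R_1$, which we call the \emph{defect}. If $y$ lifts to $R_{s+2}$, then
\begin{equation}\label{eq:defect}
\aug m=0.
\end{equation}
Indeed, the obstruction in $H^2(L,\bF_2)$ to lifting $y'$ is locally trivial away from $v$, and its invariants above $v$ add up to $\aug m$.

\begin{prop}\label{prop:moves}
Moves of level $s$ exist for every symbol and every $1\leq s<N$.
\end{prop}
\begin{proof}
A move for a larger $\Sigma$ is also a move for $\Sigma$. We enlarge $\Sigma$ so that it contains a second prime split in $L$ and inert for $\chi$. We also arrange that each subfield in (M2) has a detecting set $Q\subset\Sigma\setminus P$. To do so, first add primes detecting the finitely many classes that die over $L_\chi$, and then add a detecting set for $L$. Lemma~\ref{lem:basic}(ii) now applies with $\Sigma_1=\Sigma\setminus\{v\}$. By (M1), it still applies after a move. We write the argument for $L$; the choices below are made for all the subfields simultaneously.

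\vspace{.5em}
\noindent\underline{Level one.} Let $\bar y,\nu\in Z^1(G_\Sigma,R_1)$, with $\bar y|_{D_v}=0$ and $\nu(\sigma)=0$. In this step, pairings are composed with the coefficient of $1$, so that $c=\bar y\cup\nu$ has values in $\bF_2$.

Write $A$ as a sum of matrices $\gamma E_{pq}+\gamma^{-1}E_{qp}$ and $E_{pp}$. Let $\sigma'$ be the product of the corresponding elements $[F_p,\gamma F_q\gamma^{-1}]$ and $F_p^2$. Suppose that a sum $\sum\bar y\cup\nu$ is the coboundary of a cochain $z$ on $G_\Sigma$. Since cup products are bilinear on $G_L$, we get
\begin{equation}\label{eq:z}
z(\sigma\sigma')+z(\sigma)=z(\sigma')=\textstyle\sum\pr{A\bar y,\nu}_\Sigma.
\end{equation}
Choose $\Omega$ so that all these finitely many $z$ factor through it. Let $\psi$ be the character of a block as in Lemma~\ref{lem:blocks}(i). By \eqref{eq:flat}, (M1) holds with $\kappa=\sum\kappa_i$.

The class $\psi\cup\bar y$ is everywhere locally trivial. Hence it equals $df$ for a cochain $f$ on $G_{\Sigma\cup\ram\psi}$, and $y+2f$ is a cocycle modulo $4$ for $\chi\psi$. Put
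\[\Theta(\bar y,\nu)=\pr{f+A\bar y,\nu}_\Sigma.\]
Since $\nu$ vanishes on the $D_{\ell_i}$, this is independent of $f$ and is bilinear. If $\sum\bar y\cup\nu=dz$, then $\sum f\cup\nu+\psi\cup z$ is a global cocycle. Its invariant at $\ell_i$ is $z(F_{\ell_i})$, so reciprocity and \eqref{eq:z} give $\sum\Theta(\bar y,\nu)=0$.

Thus $\Theta$ factors through the local invariants of $\bar y\cup\nu$. So there are $\epsilon_p\in\bF_2$, independent of $\bar y$, $\nu$ and the subfield, with
\[\Theta(\bar y,\nu)=\textstyle\sum_{p\in\Sigma\setminus\{v\}}\epsilon_p\pr{\bar y,\nu}_p.\]
By duality we can change $f$ by a cocycle so that $f(\sigma)=0$ and $f=A\bar y+\epsilon_p\bar y$ at each $p\in\Sigma\setminus\{v\}$. Since $\bS$ is invertible, adding a suitable $\sum\kappa_iu_i$ to $f$ makes $y+2f$ flat. Its local classes are $(-1)^{\epsilon_p}(y+2Ay)$, and we remove the signs by conjugating the $D_p$.

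\vspace{.5em}
\noindent\underline{From level $s$ to level $s+1$.} Choose $\psi_1,\psi_2,\dots$ successively. Here $\psi_j$ is a move of level $s$ and symbol $A$, for the same $\chi$, after enlarging $L$ and $\Sigma$ by the fields and ramified primes of $\psi_1,\dots,\psi_{j-1}$. Elements of $\Gamma$ are lifted so as to fix these quadratic fields.

Let $Z$ be the finite group of cocycles of $G_\Sigma$ in $R_{s+2}\otimes\chi$ that vanish on $D_v$. For $\aug m=0$, duality gives $\mu(m)\in Z^1(G_\Sigma,R_1)$, locally trivial on $\Sigma\setminus(Q\cup\{v\})$, with values $0$ at $\sigma$ and $m$ at $\tau_v$. By (M1), it is flat for every $\chi\psi_j$.

For $y\in Z$, let $y_j'$ be given by (M2) for $\psi_j$, with defect $m_j$. Lift $y_j'-2^s\mu(m_j)$ to a flat cocycle $y_j$ modulo $2^{s+2}$ vanishing on $D_v$. On $\Sigma$ its local classes are
\[y_j=y+2^sd_j(y),\qquad d_j(y)\equiv Ay+\mu(m_j)\pmod2.\]
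By the pigeonhole principle, two indices give the same $m_j$ and $d_j$ for all $y$. Call them $1$ and $2$, in increasing order, and write $m,d$ for the common values. We show that $\psi=\psi_1\psi_2$ has level $s+1$. Property (M1) follows by composition.

Let $\iota$ generate the Galois group of the extension of $L$ cut out by $\psi_1$. Two cocycles $x,x'$ modulo $2^{s+2}$, for characters differing by $\psi_1$, can be glued if $x\equiv x'\pmod2$. The result is the cocycle
\[[x,x']=\tfrac12(x+x')+\tfrac12(x-x')\iota\]
with values in $R_{s+1}[\iota]$.

Apply (M2) for $\psi_2$ to $[y,y_1]$. At $\iota=1$ the result has the same local classes as $y_2'$ on $\Sigma\setminus\{v\}$, so it is cohomologous to $y_2'$. Its defect is therefore $m$, both at $\iota=1$ and at $\iota=-1$. Put $\iota=-1$, subtract $2^s\mu(m)$, and lift. We obtain a flat cocycle $y_{12}$ modulo $2^{s+2}$ for $\chi\psi$. It vanishes on $D_v$, is congruent to $y$ modulo $2$, and has local classes
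\[y_{12}=y+2^{s+1}e\quad\text{on }\Sigma.\]

We compute $e$. Let $\nu\in Z$. Apply (M2) for $\psi_2$ to $[\nu,\nu_1]$, and pair the result with $[y_2,y_{12}]$. Take the coefficient of $\iota$ in the reciprocity law. The primes of $\ram\psi_1$ contribute nothing, because $\nu,y_2$ are unramified there and $\nu_1,y_{12}$ are flat. After lifting $A$ to $R_{s+2}$, we obtain
\[\pr{\nu+2^sA\nu,y_2}_\Sigma=\pr{\nu_1+2^sA\nu_1,y_{12}}_\Sigma\quad\text{in }R_{s+2}.\]
The following quantities vanish modulo $2$:
\[A\,d(\nu),\qquad\pr{A\nu,d(y)}_\Sigma,\qquad\pr{d(\nu),d(y)}_\Sigma.\]
Indeed, $Ay$ and $A\nu$ vanish at Frobenius elements, $P$ and $Q$ are disjoint, and two cocycles $\mu$ pair to zero on $Q$ by reciprocity. Since $2s+1\geq s+2$, the identity becomes
\[2^s\pr{\nu,d(y)}_\Sigma=2^s\pr{d(\nu),y}_\Sigma+2^{s+1}\pr{\nu,e}_\Sigma.\]
Reciprocity for $\nu_1$ and $y_1$ gives $2^s\pr{d(\nu),y}_\Sigma=-2^s\pr{\nu,d(y)}_\Sigma$. Also $\pr{\bar\nu,\mu(m)}_\Sigma=0$. Hence
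\[\pr{\bar\nu,e+Ay}_\Sigma=0\qquad\text{for all }\nu\in Z.\]

By Lemma~\ref{lem:basic}(ii), these $\bar\nu$ represent all classes that are trivial at $v$ and lift locally to $R_{s+2}$. Locally, the liftable classes are the annihilator of the kernel of $H^1(D_p,R_1)\to H^1(D_p,R_{s+2}\otimes\chi)$. So duality gives a cocycle $\mu_0$ modulo $2$ with $2^{s+1}\mu_0=2^{s+1}(e+Ay)$ on $\Sigma\setminus\{v\}$. By (M1) we may take it flat for $\chi\psi$. Add $2^{s+1}\mu_0$ and the coboundary of $2^s\mu_0(\sigma)$ to $y_{12}$. The result satisfies (M2) at level $s+1$.
\end{proof}

\subsection{The auxiliary data}\label{sec:aux}
We return to $V$. Enlarge $S$ to contain $2$ and the ramified primes of $V$. Fix a stable lattice $T\subset V$ on which the pairing is integral, and put $\tT=T[\eta]$.

\subsubsection{The fields}
Let $L_1$ be the field cut out by $T/4$ and $\sqrt{-1}$. Let $\cG$ be the Galois group over $\bQ$ of the maximal pro-$2$ extension of $L_1$ unramified outside $S$. It is topologically finitely generated. It has no involution fixing $\sqrt{-1}$, because the corresponding pro-$2$ groups of totally complex fields have finite cohomological dimension \cite[\S10.4]{NSW}.

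By compactness, $\cG$ has a quotient $\Gamma_\infty$, a finite extension of its image in $\GL(V)$, in which every involution fixing $\sqrt{-1}$ acts trivially on $V$. This is a $2$-adic analytic group. Fix an open normal uniform subgroup $\Gamma_0$. For each large $N$, let $L$ be the fixed field of $\Gamma_0^{2^i}$, with $i$ so large that:
\begin{itemize}
\item $\mu_{2^{N+1}}\subset L$, and $\tT/2^N$ is an $R_N$-module;
\item every involution in $\Gal(L/\bQ(\sqrt{-1}))$ acts trivially on $\tT/2^N$.
\end{itemize}
Below, \emph{bounded} means bounded independently of $N$. The group $\Gamma$ has a bounded number of generators. Since $\Gamma_\infty$ is finitely presented, the kernel of $\cG\to\Gamma$ has a bounded number of normal generators.

Let $\cH_r\subset\End(\tT^r)$ be the image of the even Hermitian $r\times r$ matrices over $\bZ_2[G]$. Then
\begin{equation}\label{eq:herm}
\text{every Hermitian matrix over $R_j$ acts on $\tT^r/2^{j-1}$ as an element of $\cH_r$.}
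\end{equation}
Only involutions in the diagonal entries need comment. Those fixing $\sqrt{-1}$ act as $1$. The others satisfy $\cyc(\gamma)\equiv-1\pmod4$, so their coefficients are killed by $2$.

The $K$-span of $G$ in $\End_{K[\eta]}\tV$ is the whole algebra. It surjects onto $\End V$ by irreducibility, and the kernel is nonzero because $\tV$ is not semisimple. Hence $\cH_r$ is Zariski dense in the space of all Hermitian endomorphisms of $\tV^r$.

\subsubsection{The initial twist}
Fix a prime $\ell_0\equiv1\pmod{8\prod_{p\in S}p}$, and put $S_0=S\cup\{\ell_0\}$. For each $N$, choose $v$ and $\sigma$ for $\chi_{\ell_0}$ as in \S\ref{sec:flat}.

\begin{prop}\label{prop:init}
There are an even character $\chi$, trivial on $S$ and ramified at $\ell_0$, and a set $P=Q\sqcup J$ of primes split in $L_\chi$, with $|Q|=|J|=r$ bounded, such that the following hold. Flatness is taken outside $S_0\cup P\cup\{v\}$.
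\begin{enumerate}[label=\textup{(\alph*)}]
\item A flat class in $H^1(L,\bF_2)$, unramified at $v$ and trivial above $P$, is $0$ or $\chi$.
\item If $\aug m=0$, there is a flat $R_1$-valued cocycle $\rho(m)$, locally trivial on $S_0$ and unramified on $P$, with values $0$ at $\sigma$ and $m$ at $\tau_v$.
\item There are flat $R_1$-valued cocycles $\bar y_1,\dots,\bar y_r$, locally trivial on $S_0\cup\{v\}$ and unramified on $P$, such that $(\bar y_i(F_p))_{p\in J}$ is the identity matrix.
\end{enumerate}
\end{prop}
\begin{proof}
Start from $\chi_{\ell_0}$. At each step, $\Sigma$ consists of $S_0$, $v$ and all primes chosen so far. For each generator $\gamma$ of $\Gamma$, multiply by a block as in Lemma~\ref{lem:blocks}(ii). This gives $\rho(1+\gamma)=\sum\kappa_iu_i$. These cocycles vanish at $\sigma$, so they remain flat when later blocks are added. The elements $1+\gamma$ generate the augmentation ideal, which proves (b). Call the resulting character $\chi'$.

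Consider the Galois group of the maximal elementary abelian $2$-extension of $L$ unramified outside $S\cup\ram\chi'$. As an $R_1$-module it has a bounded number of generators, and so does the kernel of $\chi'$ in it. Choose $Q$, of bounded size $r$ divisible by $4$, whose Frobenius elements generate this kernel.

Multiply $\chi'$ by a block as in Lemma~\ref{lem:blocks}(iii) to obtain $\chi$. Each triple gives two flat cocycles $\kappa_1+\kappa_3$ and $\kappa_2+\kappa_3$. These are the $\bar y_i$, and Chebotarev's theorem supplies $J$ as in (c).

Finally, write a class as in (a) in the form $\nu+\sum\kappa_iu_i$. Then $\sum u_i=0$, so $\nu$ is unramified at $v$ and trivial on $Q$. Thus $\nu$ is $0$ or $\chi'$. After subtracting $\chi$ if necessary, the class is a combination of the $\bar y_i$, and it vanishes by (c).
\end{proof}

By (M1), properties (a) and (b) persist under moves.

\subsection{Prescribing the ramification of free cocycles}
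Let $\chi$ satisfy (a) and (b). Let $\cZ(\chi)$ be the group of flat cocycles in $R_{N-1}\otimes\chi$ that vanish on $D_v$ and whose localizations on $S_0$ lift to $R_N$.

Suppose that a flat cocycle in $R_j\otimes\chi$ vanishes on $D_v$ and has given local lifts to $R_N$ on $S_0$. Then, up to a coboundary, it lifts to an element of $\cZ(\chi)$ with those localizations. Indeed, (a) lets us apply Lemma~\ref{lem:basic}(ii) with $\Sigma_1=P\cup\{v\}$. The ramification of the lift at $v$ is killed by $2$, so it disappears modulo $2^{N-1}$.

For a row $y=(y_1,\dots,y_r)$ in $\cZ(\chi)$, define the $P\times r$ matrices
\[Y=(y_i(F_p)),\qquad D=(y_i(\tau_p)).\]
Subscripts $Q$ and $J$ select rows. We call $y$ a \emph{frame} if it is locally trivial on $S_0$, $D\equiv0\pmod2$, and $Y_J$ is invertible. By reciprocity and \eqref{eq:cup}, $\Phi=Y^*D$ is Hermitian. Lifting the $\bar y_i$ gives a frame.

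\begin{prop}\label{prop:steer}
Let $y$ be a frame, let $B$ be an $r\times r$ matrix over $R_{N-1}$, and let $\Phi_0\in\cH_r$. Suppose that, for some $C\geq1$, we have $D_Q\equiv B\pmod{2^C}$, and $\Phi-\Phi_0$ acts on $\tT^r/2^{N-2}$ as an element of $2^C\cH_r$. Then a sequence of moves leads to a character $\chi'$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\chi'$ has a frame with $D_Q\equiv B\pmod{2^{N-2}}$ and $\Phi=\Phi_0$ on $\tT^r/2^{N-2}$;
\item every element of $\cZ(\chi)$ has the same localizations modulo $2^C$ on $S_0\cup P$ as some element of $\cZ(\chi')$.
\end{enumerate}
\end{prop}
\begin{proof}
Make one move at each level $s=C,\dots,N-3$. Given an element of $\cZ$, apply (M2), subtract $2^s\rho(m)$ using \eqref{eq:defect}, and lift. This preserves its localizations on $S_0$, and those on $P$ modulo $2^s$. So (ii) holds.

For the frame, $Y$ is unchanged modulo $2^s$, and $D$ changes by $2^sAY$ modulo $2^{s+1}$. Since $D$ is divisible by $2$, the matrix $\Phi$ changes by $2^sY^*AY$ modulo $2^{s+1}$. The columns of $Y$ and the coordinate vectors of $Q$ form a basis. We can therefore prescribe $(AY)_Q$ and the even matrix $Y^*AY$ independently. Choose them to cancel $2^{-s}(D_Q-B)$ and an even Hermitian matrix representing $2^{-s}(\Phi-\Phi_0)$. The remaining error in $\Phi$ is $2^{s+1}$ times a Hermitian matrix. By \eqref{eq:herm}, the hypotheses now hold with $s+1$ in place of $s$.
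\end{proof}

\subsection{Proof of Theorem~\ref{thm:sel}}
Put $C=\lfloor N/4\rfloor$. Apply Proposition~\ref{prop:steer}, starting at level $1$, with $B=0$ and $\Phi_0=0$. This is allowed by \eqref{eq:herm}. Call the resulting character $\chi_N$. For $H\in\cH_r$, apply the proposition again, starting from $\chi_N$ at level $C$, with
\[B=2^C,\qquad\Phi_0=2^{2C}H.\]
Call the result $\chi_{N,H}$. We show that $\chi_{N,H}$ works for generic $H$ and suitable large $N$. We may assume that $r$ is independent of $N$. The letter $c$ denotes a bounded integer, which may increase from line to line.

\vspace{.5em}
\noindent\underline{Comparing $\chi_N$ and $\chi_{N,H}$.} For $\chi=\chi_N$ or $\chi_{N,H}$, let $X(\chi)$ be the group of localizations on $S_0\cup P$ of flat classes in $(\tT/2^C)\otimes\chi$ unramified at $v$. We claim that
\begin{equation}\label{eq:X}
2^cX(\chi_{N,H})\subset X(\chi_N).
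\end{equation}
Let $M$ be the Tate dual of $\tT/2^C$. By Poitou--Tate duality, it suffices to prove the corresponding inclusion for $M$ with the two characters exchanged.

Embed $M$ in a free $R_C$-module $M'$, and let $x$ be a class for $M\otimes\chi_N$ of the kind considered. Then $2x$ is represented by a cocycle vanishing on $D_v$. Its coordinates lift locally on $S_0$, because $L\supset\mu_{2^N}$ makes the local obstructions $2$-torsion. Proposition~\ref{prop:steer}(ii) gives a cocycle $x'$ in $M'\otimes\chi_{N,H}$ with the same localizations. Lemma~\ref{lem:basic}(i), applied to $M'/M$, shows that $2x'$ has values in $M$.

It remains to bound the exponent of the kernel of $H^1(D_p,M\otimes\chi)\to H^1(D_p,M'\otimes\chi)$ for $p\in S_0$. For odd $p$ the source has bounded exponent. For $p=2$, the kernel is inflated from the decomposition group in $\Gamma_\infty$. A crystalline representation that is pure of nonzero weight has no cohomology over any open subgroup of its local image \cite{CSW}. So this kernel also has bounded exponent, and \eqref{eq:X} follows.

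\vspace{.5em}
\noindent\underline{An isotropic space independent of $H$.} Let $\cF_C$ be the image in $H^1(D_2,\tT/2^C)$ of the integral classes in $\cF$. Consider the flat classes $x$ in $(\tT/2^C)\otimes\chi_N$ which are unramified at $v$, lie in $\cF_C$ at $2$, are trivial at infinity and at the other primes of $S_0$, and satisfy $x(F_J)=0$. Let $O_N\subset(\tT/2^C)^{2r}$ be the module of their vectors $(x(F_Q),x(\tau_Q))$.

Pass to a subsequence along which $O_N$ modulo $2^j$ is eventually constant for every $j$. Let $O\subset\tV^r\oplus\tV^r$ be the $K$-span of the limit. By reciprocity, $O$ is isotropic for the form $\pr{b,a'}-\pr{a,b'}$ on pairs $(a,b),(a',b')$.

The space $O'=\{o\in V^{2r}:\eta o\in O\}$ is isotropic too. To see this, suppose that the vector of $x$ lies in $\eta T^{2r}$ modulo $2^j$. Reciprocity with the frame of $\chi_N$ gives
\[Y_Q^*x(\tau_Q)+Y_J^*x(\tau_J)=0.\]
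So $x$ modulo $(\eta,2^j)$ is trivial on $P$. By Lemma~\ref{lem:basic}(i), $4x=\eta x_0$ modulo $2^j$ for a flat class $x_0$ in $(T/2^j)\otimes\chi_N$. Since $\cF$ is a free direct summand, $2^cx_0$ lies at $2$ in the reduction of $H^1_f$. It is trivial at the other places of $S_0\cup\{\infty\}$. Now apply reciprocity to two such classes $x_0$, and let $j\to\infty$.

\vspace{.5em}
\noindent\underline{Choosing $H$.} Put $Z_H=\{u\in\tV^r:(Hu,u)\in O\}$, and define $Z'_H\subset V^r$ in the same way from $O'$. Choose $H\in\cH_r$ in the Zariski open set where both spaces have minimal dimension.

Let $H'$ be Hermitian. Each $u\in Z_H$ is a limit of vectors $u_t\in Z_{H+tH'}$ as $t\to0$. Isotropy gives $\pr{H'u_t,u'}=0$ for $u'\in Z_H$. Therefore
\[\pr{H'u,u'}=0\qquad\text{for all }u,u'\in Z_H\text{ and all Hermitian }H'.\]
Taking $H'$ divisible by $\eta$ produces every symmetric bilinear form on $V^r$. Hence $Z_H\subset\eta\tV^r$, that is, $Z_H=\eta Z_H'$. The same argument for $O'$ shows that every alternating form on $V^r$ vanishes on $Z'_H$. So
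\begin{equation}\label{eq:ZH}
\dim_KZ_H\leq1.
\end{equation}

\noindent\underline{Bounding the Selmer group.} Take an integral class in $\Sel(\tV\otimes\chi_{N,H})$. It is unramified outside $S\cup\ram\chi_{N,H}$. Modulo $2^{N-2}$, twice this class is represented by a flat cocycle $w$ vanishing on $D_v$. Let $y$ be the frame of $\chi_{N,H}$, and put
\[u=Y_J^{-1}w(F_J),\qquad x=w-yu.\]
Then $x(F_J)=0$ and $x(\tau_Q)=-2^Cu$. Also $x(\tau_J)=-D_Ju$ is divisible by $2^C$, because $Y_J^*D_J=\Phi-2^CY_Q^*$. Reciprocity between $y$ and $w$ reads $\Phi u+2^Cx(F_Q)=0$, so
\[x(F_Q)\equiv-2^CHu\pmod{2^{N-2-C}}.\]
By Lemma~\ref{lem:basic}(i), $x=2^{C-1}x_1$ for a flat cocycle $x_1$. This has two consequences.

First, $w\equiv yu\pmod{2^{C-1}}$. If the original class is primitive modulo torsion, it follows that $u\not\equiv0\pmod4$.

Second, modulo $2^C$ the cocycle $x_1$ has $x_1(F_J)=0$, and its vector on $Q$ is $-2(Hu,u)$. Since $y$ is locally trivial on $S_0$, the classes $x$ and $w$ agree there. The integral classes in $\cF$ are saturated, and $H^0(D_2,\tV)=H^2(D_2,\tV)=0$. So $2^cx_1$ satisfies the local conditions defining $O_N$. By \eqref{eq:X},
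\[2^c(Hu,u)\in O_N.\]

Suppose that $\dim\Sel(\tV\otimes\chi_{N,H})\geq2$ for all large $N$ in our subsequence. Apply the above to two members of a basis of the Selmer lattice, and pass to a limit of their vectors $u$. The limits are linearly independent by the first consequence. They lie in $Z_H$ by the second. This contradicts \eqref{eq:ZH}.\qed

\section{The non-vanishing theorems}\label{sec:end}

\subsection{The main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Enlarge $S$ to contain $2$ and the ramified primes of $\Pi$, and take $\chi$ from Theorem~\ref{thm:sel}. The representation $\Pi\otimes\chi$ satisfies (H1)--(H3), and
\[\varepsilon(\tfrac12,\Pi\otimes\chi)=\chi(-1)^n\varepsilon(\tfrac12,\Pi)=1.\]
Since $\dim\Sel(\tV\otimes\chi)\leq1$, Theorem~\ref{thm:conv} gives $L(\frac12,\Pi\otimes\chi)\neq0$. Adding $\ram\chi$ to $S$ and repeating gives infinitely many characters.
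\end{proof}

\subsection{The corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:siegel}]
We have $a_1-a_2=l_2-2$, so (H3) holds. Write the Satake parameters of $\Pi_2$ as $\alpha^{\pm1},\beta^{\pm1}$. By assumption, $1$ and the four numbers $\alpha^{\pm1}\beta^{\pm1}$ are distinct. So there are four $\varphi$-stable Lagrangians, each giving a simple eigenvalue on the exterior square. They are the coordinate Lagrangians of a symplectic basis, so one of them is transverse to the Lagrangian $\Fil^0$. This gives (H2) and proves (i).

In level one and even scalar weight, all quadratic twists have root number $+1$. Apply the theorem to $\Pi$, and to its twist by an odd quadratic character trivial at $2$ and $p$. We obtain infinitely many pairs of coprime fundamental discriminants $d_+>0>d_-$, split at $p$, whose twists do not vanish. By \cite{FM}, the Bessel period of $F$ for a class group character $\Lambda$ is nonzero exactly when the central value of $\Pi$ twisted by the automorphic induction of $\Lambda$ is nonzero. Take for $\Lambda$ the genus character of the factorization $d_+d_-$.

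If $L(\frac12,\Pi)\neq0$, we may take $d_+=1$. The period is then a nonzero multiple of a coefficient of the Koecher--Maass series. Conversely, every coefficient of that series is a combination of Bessel periods with trivial character, evaluated on translates of $F$. These all vanish if $L(\frac12,\Pi)=0$, again by \cite{FM}.
\end{proof}

Here is the deduction of irreducibility mentioned in the introduction. Suppose that $n=2$ and $V$ is reducible. Purity forces two irreducible summands of dimension two, each with jumps adding up to $-1$. Since the jumps are distinct, each summand is nondegenerate for the symplectic form, and hence odd. The main theorem of \cite{Op} asserts that such regular de Rham representations are modular. That would contradict the cuspidality of $\Pi$.

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
The symmetric powers are cuspidal \cite{NT}, and their Galois representations are irreducible because $f$ is not CM. The gaps $a_i-a_{i+1}$ are at least $3$. In $\Dc$ of the representation of $f$, choose a $\varphi$-eigenvector $e$ outside the Hodge line. Let $W$ consist of the polynomials of degree $2n-1$ divisible by $e^n$. This Lagrangian is transverse to $\Fil^0$. Its determinant gives a simple eigenvalue, because the ratio of the Satake parameters is not a root of unity.

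For $\Delta$, the Hecke eigenvalue $-24$ at $2$ gives the distinct slopes $3$ and $8$, so the hypothesis holds. Finally,
\[\varepsilon(\tfrac12,\Sym^{2n-1}\Delta\otimes\chi)=(-1)^{n(n-1)/2}\chi(-1)^n\]
for every quadratic $\chi$. If $n\equiv2\pmod4$, this is always $-1$. Otherwise it is $+1$ for $\chi=1$ or $\chi=\chi_7$, and Theorem~\ref{thm:main} applies to that twist.
\end{proof}

\end{document}
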